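\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{esint}

\newcommand{\en}[1]{\left\langle #1\right\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dd}{\,\mathrm{d}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Stochastic homogenization to all orders: complete expansions for the law of the solution and for the Green's function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider linear elliptic equations and systems in divergence form whose coefficients are
stationary, rapidly mixing, and of arbitrary contrast. We show that the statistics of the solution
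can be expanded to every order in the scale ratio $\e$. The $n$-th cumulant of macroscopic
observables is $\e^{(n-1)d}$ times an asymptotic power series in $\e$ and $\e^d\ln\e$, and the ensemble
enters each coefficient through finitely many numbers. Under stretched exponential mixing, the law of the
fluctuations has a complete Edgeworth expansion. All moments of the mixed second derivative of the
quenched Green's function have complete expansions at infinity.
The only input from homogenization theory is the qualitative sublinearity of the corrector couple $(\phi,\sigma)$.
\end{abstract}


\section{A short account of higher-order stochastic homogenization, and of where it stops}

Let $\e$ be the ratio between the microscopic scale of a coefficient field $a$ and the scale of the data in an
equation for $-\nabla\cdot a\nabla$. If $a$ is periodic, the solution has an expansion to every order in $\e$.
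If $a$ is random, the leading term is still given by a constant coefficient $a_h$, and much of
quantitative stochastic homogenization is a search for the terms that follow.

\medskip

The size of the first correction is well understood, through the work of Gloria \& Otto \cite{GO1,GO2},
Armstrong \& Smart \cite{AS}, Gloria, Neukamm \& Otto \cite{GNO}, and Armstrong, Kuusi \& Mourrat \cite{AKM};
mixing assumptions are treated in \cite{AM,AK}. Our starting point is the note \cite{BGO} by Bella, Giunti \& Otto.
They compare the mixed second derivative of the quenched Green's function to its two-scale expansion, and bound the
relative error by $|x|^{-\beta}\ln|x|$ if the corrector couple $(\phi,\sigma)$ grows with exponent $1-\beta\in(0,1)$
around the two points involved. Optimal bounds on the moments of that derivative go back to Marahrens \& Otto \cite{MO}.

\medskip

Three lines of work go to higher order, and each ends after finitely many terms.
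Higher-order correctors describe oscillations and multipoles \cite{Gu,BFFO,BGO2}. They are stationary only
below order $\frac d2$, which is the order at which fluctuations appear. The fluctuations are asymptotically Gaussian, as shown by
Gu \& Mourrat \cite{GM}, and are governed by the homogenization commutator of Duerinckx, Gloria \& Otto \cite{DGO}.
The higher-order version of this theory, by Duerinckx \& Otto \cite{DO}, reaches a total accuracy of about $\e^d$.
Finally, for the expectation of the solution, Bourgain \cite{B} and Kim \& Lemm \cite{KL} come close to order $2d$
when the contrast is small, see also \cite{DGL}. At arbitrary contrast, Duerinckx \cite{Du} obtains every order below $d$ for Gaussian
ensembles. For recent work on the averaged Green's function we refer to \cite{CD}.

\medskip

This leaves the question whether a random medium has a complete expansion at all. We show that it does, in law,
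and that one new quantity suffices to write it down: besides $\e$, one needs $\e^d\ln\e$.
This holds for the expectation, for the variance, and for all higher cumulants. It requires neither small contrast nor
symmetry, and it requires no product structure or functional inequality on the probability space.

\medskip

The proof does not use large-scale regularity or any earlier quantitative estimate, but it borrows several ideas.
Removing the small scales and then perturbing in what is left is the method of the renormalization group, as in \cite{GK}.
Armstrong, Hannukainen, Kuusi \& Mourrat \cite{AHKM} found that alternating between a massive heterogeneous problem and
the homogenized problem gives a rapidly converging iteration; Theorem \ref{Tpath} below is a variant of this.
The commutator comes from \cite{DGO}, and the principle that systematic errors are quadratic in random ones is familiar from \cite{GO2,AKM}.
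Lemma \ref{L} is a relative of Weinberg's theorem on Feynman integrals \cite{W}, and we pass from
cumulants to laws by the method of \cite{SS}. What we add is a way to transfer the asymptotics of
single Feynman integrals to the non-perturbative problem, without ever summing a perturbation series.


\section{Setting, and the idea of this work}

Let $d\ge2$ and $\lambda>0$. A coefficient field is a measurable, not necessarily symmetric, matrix field with
\begin{equation}\label{ell}
\xi\cdot a(x)\xi\ge\lambda|\xi|^2,\qquad|a(x)\xi|\le|\xi|\qquad\mbox{for all }x,\xi\in\R^d.
\end{equation}
We use scalar notation. All statements and proofs apply to systems that are elliptic in this sense.

\medskip

We fix an ensemble $\en{\cdot}$ of coefficient fields that is stationary under shifts by $\Z^d$ and {\it rapidly mixing}.
By this we mean that there are $K<\infty$ and a bounded function $\alpha$, decaying faster than every power, such that
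\begin{equation}\label{mix}
|\en{XX'}-\en{X}\en{X'}|\le\big(1+{\rm diam}(U\cup U')\big)^K\,\alpha\big({\rm dist}(U,U')\big)
\end{equation}
whenever $|X|,|X'|\le1$, $X$ depends only on $a|_U$, $X'$ depends only on $a|_{U'}$, and $U,U'$ are bounded.
Every ensemble with a finite range of dependence qualifies. We write $\|\cdot\|_p$ for the norm of $L^p(\en{\cdot})$,
$\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the scalar product of $L^2(\R^d)$, and $\kappa_n$ for the joint cumulant of $n$ random variables.

\medskip

We need one known result \cite{GNO}. For a stationary and ergodic ensemble, there is a constant elliptic matrix $a_h$ and there are,
almost surely, scalar fields $\phi_i$ and skew-symmetric fields $\sigma_i$ in $H^1_{\rm loc}$ with
\begin{equation}\label{cor}
a(e_i+\nabla\phi_i)=a_he_i+\nabla\cdot\sigma_i,\qquad
\lim_{r\uparrow\infty}\frac1{r^2}\fint_{B_r}\Big|(\phi,\sigma)-\fint_{B_r}(\phi,\sigma)\Big|^2=0.
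\end{equation}
This applies here: (\ref{mix}) implies ergodicity, and a uniformly distributed shift turns $\Z^d$-stationarity into $\R^d$-stationarity.

\medskip

Our object is the Helmholtz projection $T$, defined by $Tf=\nabla u\in L^2$ where $\nabla\cdot a\nabla u=\nabla\cdot f$.
Whenever the Green's function exists, the kernel of $T$ off the diagonal is $\nabla_x\nabla_yG(x,y)$.
The same operator for $a_h$ is denoted by $\Gamma$. Its symbol
\[
m(k)=k\otimes(k\cdot a_hk)^{-1}k
\]
is homogeneous of degree zero and smooth away from the origin. An {\it observable} is a family of random variables
\begin{equation}\label{obs}
O_\e=\e^d\big(\zeta g(\e\cdot),\,T\zeta'f(\e\cdot)\big).
\end{equation}
Here $f,g$ are deterministic Schwartz vector fields, and $\zeta,\zeta'$ are bounded stationary matrix fields whose values at $x$
are functions of $a|_{B_1(x)}$. For $\zeta=\zeta'={\rm id}$ this is $\int g\cdot\nabla u_\e$, where
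$\nabla\cdot a(\frac\cdot\e)\nabla u_\e=\nabla\cdot f$. The choice $\zeta=a^*$ gives the flux, and general $\zeta$ probe the
oscillations of $\nabla u_\e$.

\medskip

We separate scales by a mass that acts on low frequencies only. Fix an even smooth function $0\le\chi\le1$,
equal to $1$ on $B_{1/2}$ and supported in $B_1$, whose Fourier transform is $O(\exp(-|x|^{3/5}))$;
a cut-off of Gevrey class $\frac32$ will do. For $\ell\ge1$, let $\mu_\ell$ and $\Pi_\ell$ be the Fourier multipliers with symbols
$\ell^{-2}\chi(\ell k)$ and $\chi(\ell k/2)$. Define
\[
T_\ell f=\nabla u,\qquad\mbox{where}\quad\mu_\ell u-\nabla\cdot a\nabla u=-\nabla\cdot f .
\]
This problem is coercive on $H^1$, because $\ell^{-2}\chi(\ell k)+\lambda|k|^2\ge c(\ell^{-2}+|k|^2)$.
Let $\Gamma_\ell$ be the same operator for $a_h$, put $T_\infty=T$ and $\Gamma_\infty=\Gamma$, and set
\begin{equation}\label{def}
V:=a-a_h,\qquad\tau_\ell:=V-VT_\ell V,\qquad B_\ell:=\Pi_\ell\tau_\ell\Pi_\ell,\qquad S_\ell:=\Gamma-\Gamma_\ell.
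\end{equation}
The operator $\tau_\ell$ is a localized homogenization commutator, and $B_\ell$ is its average on scale $\ell$.
(Balls will from now on be written with their center, as in $B_R(x)$.)
The operator $S_\ell$ is deterministic and has a long range.

\medskip

The idea is as follows. With $\ell=\e^{-1/8}$, a finite expansion in powers of $B_\ell S_\ell$ represents $T$ up to any prescribed power of $\e$.
The cumulants of this expansion are finite sums of Feynman integrals. Their vertices depend on $\ell$ in a way we do not know.
However, all of these integrals nearly solve one and the same Euler differential equation in $\e$, whatever the vertices are.
So the true cumulant, which does not depend on $\ell$, nearly solves this equation too, and that forces it to have an expansion.


\section{Main results}

We write $y(\e)\sim\sum\ldots$ if, for every $s$, the difference between $y(\e)$ and the finitely many terms in which $\e$
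has an exponent $\le s$ (logarithms being disregarded) is $O(\e^s)$ as $\e\downarrow0$. The same notation is used with $|x|^{-1}$ in place of $\e$.
Ellipticity, stationarity and (\ref{mix}) are assumed throughout.

\begin{theorem}\label{Tcum}
For every $n\ge1$ and all observables $O^1,\ldots,O^n$ there are numbers $c_{ij}$ such that
\begin{equation}\label{main}
\kappa_n(O^1_\e,\ldots,O^n_\e)\sim\e^{(n-1)d}\sum_{i,j\ge0}c_{ij}\,\e^i\,(\e^d\ln\e)^j.
\end{equation}
As a function of the $2n$ Schwartz fields, $c_{ij}$ is a multilinear form that lies in a finite-dimensional space
determined by $d,n,i,j$ and $a_h$ alone.
\end{theorem}

The second statement extends to all orders the fact that the leading term sees the medium only through $a_h$:
to any fixed accuracy, the macroscopic statistics are governed by finitely many material constants.
The prefactor in (\ref{main}) is that of an average of $\e^{-d}$ independent variables, so the first term already contains the central limit theorem.
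Under a slightly stronger assumption we obtain all corrections to it.

\begin{corollary}\label{C}
Suppose that $\alpha(r)\le C\exp(-r^\gamma)$ for some $\gamma>0$. Let $O_\e$ be a finite vector of observables,
$Z_\e:=\e^{-d/2}(O_\e-\en{O_\e})$, and let $Z$ be the centered Gaussian vector whose covariance is the limit of that of $Z_\e$.
There are polynomials $R_{ij}$, with $R_{00}=1$, such that for every Schwartz function $\Psi$
\[
\en{\Psi(Z_\e)}\sim\sum_{i,j\ge0}\e^{i/2}(\e^d\ln\e)^j\;\mathbb{E}\big[(R_{ij}(\nabla)\Psi)(Z)\big].
\]
\end{corollary}

Our second main result concerns the Green's function, averaged on the unit scale as in \cite{BGO}.
Let $f,g$ be vector fields supported in $B_1(0)$ with $\|f\|,\|g\|\le1$. They may depend on $a|_{B_1(0)}$.
For $x\in\Z^d$ put $g_x:=g(a(x+\cdot),\cdot-x)$ and
\[
\G(x):=(g_x,Tf),\qquad\mbox{that is,}\qquad\G(x)=\iint g_x(x')\cdot\nabla\nabla G(x',y')f(y')\dd y'\dd x'\quad\mbox{for }|x|>2.
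\]

\begin{theorem}\label{Tgreen}
For every $n\ge1$ and all $\G_1,\ldots,\G_n$ of this form there are smooth functions $H_{ij}$ on the unit sphere such that, as $|x|\uparrow\infty$ in $\Z^d$,
\begin{equation}\label{green}
\en{\G_1(x)\cdots\G_n(x)}\sim\frac1{|x|^{nd}}\sum_{i,j\ge0}H_{ij}\Big(\frac x{|x|}\Big)\frac1{|x|^i}\Big(\frac{\ln|x|}{|x|^d}\Big)^j.
\end{equation}
\end{theorem}

Logarithms do occur, and at the first place that (\ref{green}) allows. For an example take $d=2$ and the two-component system
$a=\frac23({\rm id}+\frac12\xi J)$, where $J=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ acts on the components
and $\xi$ takes independent symmetric signs on the unit squares $Q_z$ centered at $z\in\Z^2$. Since $J^2=0$, the off-diagonal block of $T$ is a multiple of
$\Gamma^0\xi\Gamma^0$, where $\Gamma^0$ is the Helmholtz projection of the Laplacian. Let $f,g$ be a radial bump $\varrho$ times coordinate vectors.
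The sum of the second moments of the four entries of this block is then a multiple of
\[
\sum_{z\in\Z^2}\Big|\int_{Q_z}(\Gamma^0*\varrho)(x-y)\,(\Gamma^0*\varrho)(y)\dd y\Big|^2 .
\]
The kernel $2\pi|y|^2\Gamma^0(y)$ is a reflection, so away from $0$ and $x$ the summand is $c|z|^{-4}|x-z|^{-4}$ to leading order.
For $|z|\le\frac12|x|$, expand the first factor to second order in $y$, and argue symmetrically near $x$.
Because $\Delta|x|^{-4}=16|x|^{-6}$, the sum equals two homogeneous terms of degrees $-4$ and $-5$, plus $c'|x|^{-6}\ln|x|+O(|x|^{-6})$ with $c'>0$.

\medskip

Both theorems rest on a pathwise statement. For $q\in\mathbb{N}$ let
\begin{equation}\label{Tq}
T^{(q)}_\ell:=T_\ell+(1-T_\ell V)\sum_{j=0}^{q-1}S_\ell(-B_\ell S_\ell)^j\,(1-VT_\ell).
\end{equation}
In this expression all random factors are localized on scale $\ell$. Longer distances are bridged by the homogenized operator alone.

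\begin{theorem}\label{Tpath}
For all $q\in\mathbb{N}$ and $p<\infty$ there is a constant $C$ with the following property. If $\ell\ge1$ and $f$ is a random vector field with $\|f\|\le1$,
supported in a deterministic ball of radius $d$, then
\[
\en{\|(T-T_\ell^{(q)})f\|^p}^{\frac1p}\le C\ell^{-q/7}.
\]
\end{theorem}

The Euler equation mentioned above is given by the polynomial
\[
P_N(z):=\prod_{i=0}^N(z+i)^{1+\lfloor i/d\rfloor}.
\]
We denote by $\D$ the logarithmic derivative, $\D y(M)=My'(M)$. The kernel of $P_N(\D)$ is spanned by the functions
$M^{-i}(M^{-d}\ln M)^j$ with $i+jd\le N$.

\begin{lemma}\label{L}
Let $l_0:X_0\to Y_0$ be a surjective linear map of finite-dimensional real vector spaces, and let $(l_e)_{e\in E}$ be finitely many non-zero linear forms on $X_0$.
Use the same letters for the induced maps from $X:=X_0\otimes\R^d$ to $Y:=Y_0\otimes\R^d$ and to $\R^d$.
Let $m_e$ be smooth on $\R^d\setminus\{0\}$ and homogeneous of degree zero. For $\Phi\in C_c^\infty(X)$ put
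\begin{equation}\label{I}
I(M):=\int_X\Phi(k)\,F(Ml_0k)\prod_{e\in E}m_e(l_ek)\dd k.
\end{equation}
Assume one of the following:
\begin{itemize}
\item[(a)] $F$ is a Schwartz function on $Y$, and $D_0:=\dim Y>0$.
\item[(b)] $Y=\R^d$, $F(k)=e^{i\theta\cdot k}$ with $|\theta|=1$, the form $l_0$ is not a linear combination of fewer than $n$ of the $l_e$, and $D_0:=nd$.
\end{itemize}
Then for every $N$
\begin{equation}\label{euler}
|P_N(\D)(M^{D_0}I(M))|\le CM^{-N}\qquad\mbox{for }M\ge1.
\end{equation}
In case (a) there are, moreover, finitely many linear functionals of $F$, independent of $\Phi$, whose vanishing implies $|M^{D_0}I(M)|\le CM^{-N}$.
Both constants are uniform in $\theta$, and for $\Phi$ in a bounded subset of $C_c^\infty(X)$.
\end{lemma}

A bounded subset is one with a common compact support and a uniform bound on each derivative.

\medskip

Let us say what is not claimed. The series are asymptotic only. The constants depend on the ensemble in a non-explicit way, through (\ref{cor}).
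We do not compute the coefficients, which in general are non-local forms. In particular, the Bourgain--Spencer question \cite{DGL,Du}
of how many terms of the expectation come from a differential operator is not addressed here.


\section{Proofs}

We begin with Theorem \ref{Tpath}, and prove the deterministic Lemma \ref{L} last.
The symbol $\lesssim$ means $\le C$, where $C$ may depend on the ensemble, on the test fields and on fixed exponents such as $n,N,p,q$,
but never on $\ell$, $L$, $M$, $\e$ or on points in space. The same applies to constants $c>0$.
To work {\it in units of $\ell$} means to conjugate by the unitary dilation $f\mapsto\ell^{d/2}f(\ell\cdot)$.
Then $a$ becomes $a(\ell\cdot)$, which is stationary under $\ell^{-1}\Z^d$. The operators $\mu_\ell$, $\Pi_\ell$, $S_\ell$ become fixed
operators $\mu$, $\Pi$, $S$. We write $\eta$ for the convolution kernel of $\Pi$, and $\eta_x:=\eta(\cdot-x)$.

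\medskip

We record two elementary facts. First, the symbol of $S$ vanishes for $|k|\ge1$, and $S=\Gamma(1-a_h\Gamma_1)$, where $\Gamma_1$ has a smooth symbol. Therefore
\begin{equation}\label{S}
\mbox{the symbol of $S$ is $m$ times a function in $C_c^\infty$, and its kernel satisfies }|S(x)|\lesssim(1+|x|)^{-d}.
\end{equation}
Second, if $s>0$ is not an integer, then
\begin{equation}\label{ode}
P_N(\D)y=O(L^{-s})\quad\Longrightarrow\quad y(L)=\sum_{i+jd<s}c_{ij}L^{-i}(L^{-d}\ln L)^j+O(L^{-s})\qquad\mbox{as }L\uparrow\infty.
\end{equation}
Indeed, each factor $\D+i$ has a right inverse that preserves the class $O(L^{-s})$: integrate from infinity if $i<s$ and from a fixed point if $i>s$.
So $y$ is an element of the kernel plus $O(L^{-s})$. This also holds for functions with values in a Banach space.

\bigskip

{\sc Proof of Theorem \ref{Tpath}}. We state the steps first and give the arguments afterwards.

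\medskip

{\bf Step 1}. Change of scale. For $1\le\ell<L\le\infty$ let $S_{\ell,L}:=\Gamma_L-\Gamma_\ell$ and $W:=S_{\ell,L}-S_{\ell,L}\tau_LS_{\ell,L}$.
Then $\|W\|\lesssim1$, $W=\Pi_\ell W=W\Pi_\ell$, and
\begin{align}
T_L&=T_\ell+(1-T_\ell V)W(1-VT_\ell),\label{a1}\\
\tau_L&=\tau_\ell-\tau_\ell W\tau_\ell,\label{a2}\\
W&=S_{\ell,L}-WB_\ell S_{\ell,L}.\label{a3}
\end{align}

\medskip

{\bf Step 2}. Locality. We work in units of $\ell$. Call a function $X$ of the coefficient field {\it localized at $x$} if $|X|\lesssim1$ and if,
for every $R$, altering the coefficient field outside $B_R(x)$ changes $X$ by $\lesssim e^{-c\sqrt R}$.
Let $A$ be a fixed non-commutative polynomial in $T_\ell$, $V$, and multiplication operators like $\zeta$ in (\ref{obs}).
Then the kernel $b(x,y)=(\eta_x,A\eta_y)$ of $\Pi A\Pi$ satisfies
\begin{equation}\label{vertex}
|b(x,y)|\lesssim e^{-c\sqrt{|x-y|}},\qquad b(x,y)\mbox{ is localized at }x.
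\end{equation}
It is stationary under simultaneous shifts of $x,y$ by $\ell^{-1}\Z^d$, and in each variable it only has frequencies $|k|\le2$.
We call $\Pi A\Pi$ a {\it vertex}.
If $g$ is supported in $B_d(x)$ and $\|g\|\le1$, then $(g,A\eta_y)$ and $(\eta_y,Ag)$ obey the same pointwise bound.
They are localized at $x$ if $g$ depends only on the coefficients in $B_d(x)$.

\medskip

{\bf Step 3}. Cumulants. There is a non-increasing function $\omega$, independent of $\ell$ and decaying faster than every power,
with the following property. If $X_i$ is localized at $x_i$ and $\Delta$ is the diameter of $\{x_1,\ldots,x_\nu\}$, then
\begin{equation}\label{cum}
|\kappa_\nu(X_1,\ldots,X_\nu)|\le(C\nu)^{C\nu}\,\omega(\Delta/\nu),
\end{equation}
with $C$ independent of $\nu$. If $\alpha$ decays like a stretched exponential, so does $\omega$.
Moreover, if $X(z)$ is localized at $z$ for every $z$, and $w$ is deterministic with $\int|w|\lesssim1$ and $|w|\lesssim M^{-d}$, $M\ge1$, then
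\begin{equation}\label{conc}
\Big\|\int w\,(X-\en{X})\Big\|_p\lesssim M^{-d/2}.
\end{equation}

\medskip

{\bf Step 4}. Control through the corrector. Let $b_\ell$ be the kernel of $B_\ell$ in units of $\ell$, and
$\delta_p(\ell):=\sup_{x,y}\|b_\ell(x,y)\|_p$. Then $\delta_2(\ell)\to0$ as $\ell\uparrow\infty$.

\medskip

{\bf Step 5}. Self-improvement. For $2\ell\le L<\infty$ and $2\le p<\infty$,
\begin{equation}\label{impr}
\delta_p(L)\lesssim\delta_2(\ell)^{7/4}+\frac\ell L,
\end{equation}
and consequently $\delta_p(L)\lesssim L^{-1/6}$.

\medskip

{\bf Step 6}. Conclusion.

\medskip

{\sc Argument for Step 1}. All operators are bounded on $L^2$ by the energy estimate, uniformly in $\ell$ and $L$.
The symbol of $S_{\ell,L}$ vanishes for $|k|\ge1/\ell$, and that of $\Pi_\ell$ equals $1$ for $|k|\le1/\ell$.
So $\Pi_\ell$ can be inserted on either side of $S_{\ell,L}$, and of $W$.
Moving $V$ to the right-hand side of the defining equations gives
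\[
T_\ell=\Gamma_\ell(1-VT_\ell)=(1-T_\ell V)\Gamma_\ell,
\]
and the same for $L$. Multiplying out, we obtain
\begin{equation}\label{a4}
T_L-T_\ell=(1-T_LV)S_{\ell,L}(1-VT_\ell)=(1-T_\ell V)S_{\ell,L}(1-VT_L).
\end{equation}
The second form yields $1-T_LV=(1-T_\ell V)(1-S_{\ell,L}\tau_L)$. Inserting this into the first form gives (\ref{a1}).
Multiplying (\ref{a1}) by $V$ on both sides gives (\ref{a2}). Doing the same with the first form of (\ref{a4}) gives
$\tau_L=\tau_\ell-\tau_LS_{\ell,L}\tau_\ell$. Hence $W=S_{\ell,L}-W\tau_\ell S_{\ell,L}$, which is (\ref{a3}).

\medskip

{\sc Argument for Step 2}. Consider bounded weights $\psi$ with
\[
|\psi(z)-\psi(z')|\le c_0\min\{|z-z'|,|z-z'|^{1/2}\},
\]
and call $A$ local if $\|e^\psi Ae^{-\psi}\|\lesssim1$ for all of them. Bounded multiplication operators are local, and
locality passes to sums, products and adjoints. We show that $T_\ell$ is local if $c_0$ is small.
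By the decay of the kernel of $\mu$ and Young's inequality, $\|e^\psi\mu e^{-\psi}-\mu\|\lesssim c_0$.
Test the equation for $u$ with $e^{2\psi}u$ and put $v=e^\psi u$:
\[
(v,e^\psi\mu e^{-\psi}v)+\big(\nabla v+v\nabla\psi,\,a(\nabla v-v\nabla\psi)\big)=(\nabla v+v\nabla\psi,\,e^\psi f).
\]
The left-hand side is at least $(c-Cc_0)\|v\|_{H^1}^2$. Thus $\|e^\psi\nabla u\|\lesssim\|e^\psi f\|$, as desired.

Taking for $\psi$ truncations of $c_0(1+|\cdot-x|)^{1/2}$, we find for every local $A$
\begin{equation}\label{wt}
\big\|e^{c_0\sqrt{|\cdot-x|}}A^*\eta_x\big\|\lesssim1.
\end{equation}
Pairing with $\eta_y$ gives the pointwise bound in (\ref{vertex}). Now let $a,a'$ agree in $B_R(x)$. We have
$T_\ell(a)-T_\ell(a')=T_\ell(a)(a'-a)T_\ell(a')$. So $A(a)-A(a')$ is a finite sum of terms $A_1\vartheta A_2$,
where $A_1,A_2$ are local and $\vartheta$ is a bounded field that vanishes in $B_{R-1}(x)$.
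Estimate (\ref{wt}) for $A_1$ shows that $b(x,y)$ is localized at $x$. The same proof works with $g$ in place of $\eta_x$, and with $A^*$ in place of $A$.
Stationarity and the frequency restriction are clear from the definition.

\medskip

{\sc Argument for Step 3}. Let $r=\Delta/\nu$, which we may assume positive. The points can be split into two non-empty groups at distance at least $r$.
Replace $X_i$ by its value for the coefficient field that is set equal to the identity outside $B_{r/3}(x_i)$, and use (\ref{mix}).
This shows that the expectation of any product of distinct $X_i$ factorizes over the two groups, up to an error of at most
\[
C^\nu\Big(e^{-c\sqrt r}+(1+2\nu\ell r)^K\alpha(\ell r/3)\Big).
\]
The cumulant is a polynomial in these expectations, the moduli of whose coefficients sum to at most $\nu^{2\nu}$,
and it vanishes when they factorize exactly. This gives (\ref{cum}) with $\omega(r)=e^{-c\sqrt r}+\sup_{t\ge r}(1+t)^K\alpha(t/3)$.

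By (\ref{cum}), the cumulant of order $\nu\ge2$ of $\int wX$ is $\lesssim M^{-(\nu-1)d}\le M^{-\nu d/2}$.
Expressing even centered moments through cumulants gives (\ref{conc}).

\medskip

{\sc Argument for Step 4}. In units of $\ell$, the corrector couple is $\ell^{-1}(\phi,\sigma)(\ell\cdot)$. We denote it again by $(\phi,\sigma)$
and normalize it to have mean zero on $B_1(0)$. By (\ref{cor}) and a dyadic decomposition,
\[
\Lambda^2:=\int(1+|z|)^{-d-3}|(\phi,\sigma)|^2\dd z\longrightarrow0\qquad\mbox{almost surely as }\ell\uparrow\infty.
\]
By stationarity we may assume $|y|\le d$. We have $\tau_\ell(\eta_ye_i)=V(\eta_ye_i+\nabla u)$, where
$\mu u-\nabla\cdot a\nabla u=\nabla\cdot(\eta_yVe_i)$. By (\ref{cor}) and the skew-symmetry of $\sigma_i$, the two-scale error $v:=u-\eta_y\phi_i$ solves
\[
\mu v-\nabla\cdot a\nabla v=\nabla\cdot\big((\phi_ia-\sigma_i)\nabla\eta_y\big)-\mu(\eta_y\phi_i).
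\]
Hence $\|\nabla v\|\lesssim\Lambda$. Furthermore,
\[
\tau_\ell(\eta_ye_i)=\eta_y(\nabla\cdot\sigma_i-a_h\nabla\phi_i)+V(\phi_i\nabla\eta_y+\nabla v).
\]
We test with $\eta_x$ and integrate by parts in the first term. This gives $|b_\ell(x,y)|\lesssim\min\{1,\Lambda\}$ for all $x$,
and the claim follows by dominated convergence.

\medskip

{\sc Argument for Step 5}. We work in units of $\ell$ and put $M=L/\ell\ge2$. Let
\[
\beta(z):=\int b_\ell(z,y)\dd y,\qquad\beta'(z):=\int b_\ell(y,z)^*\dd y.
\]
By (\ref{vertex}), both are localized at $z$, and
\begin{equation}\label{beta}
\|\beta(z)\|_2+\|\beta'(z)\|_2\lesssim\int\min\{\delta_2(\ell),e^{-c\sqrt{|y|}}\}\dd y\lesssim\delta_2(\ell)^{7/8}.
\end{equation}
The function $\en{\beta}$ is $\ell^{-1}\Z^d$-periodic and has frequencies $|k|\le2$, so it is constant.
The pointwise bound in (\ref{vertex}) also implies
\[
\|B_\ell f-\beta f\|+\|B_\ell^*f-\beta'f\|\lesssim\|\nabla f\|.
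\]
Let $f=\eta_y(\cdot/M)$ and $g=\eta_x(\cdot/M)$, each multiplied by a coordinate vector. Then $\Pi f=f$ and $\Pi g=g$.
By (\ref{a2}), the corresponding entry of $b_L(x,y)$ equals
\begin{align*}
M^{-d}(g,\tau_Lf)&=M^{-d}(g,B_\ell f)-M^{-d}(B_\ell^*g,WB_\ell f)\\
&=M^{-d}(g,\beta f)+O\Big(M^{-d}\int\big(|\beta|^2|f|^2+|\beta'|^2|g|^2\big)+M^{-1}\Big).
\end{align*}
We apply (\ref{conc}) to $\beta$, $|\beta|^2$ and $|\beta'|^2$. With (\ref{beta}) and $d\ge2$ we get
\[
\Big\|b_L(x,y)-\en{\beta}\int\eta_x\eta_y\Big\|_p\lesssim\delta_2(\ell)^{7/4}+M^{-1}.
\]
Take $p=2$ and $x=y=0$, and let $L\uparrow\infty$ at fixed $\ell$. Step 4 then gives $|\en{\beta}|\lesssim\delta_2(\ell)^{7/4}$, and (\ref{impr}) follows.

Choose a small $t_0>0$ and, by Step 4, a scale $\ell_0$ with $\delta_2(\ell_0)\le t_0$. Put $t_{j+1}=t_j^{3/2}$ and $\ell_{j+1}=\ell_jt_j^{-2}$.
By (\ref{impr}) and induction, $\delta_2(\ell_{j+1})\le Ct_j^{7/4}\le t_{j+1}$. The product $\ell_jt_j^4$ does not depend on $j$.
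For $\ell_{j+1}\le L\le\ell_{j+2}$ we therefore have $L\lesssim t_j^{-9}$, and (\ref{impr}) with $\ell=\ell_j$ yields
$\delta_p(L)\lesssim t_j^{7/4}\lesssim L^{-7/36}\le L^{-1/6}$. For $L\le\ell_1$ we use $\delta_p\lesssim1$.

\medskip

{\sc Argument for Step 6}. We work in units of $\ell$, and may assume that $p\ge2$. Let $f$ be supported in $B_d(x_0)$.
By (\ref{a1}) and (\ref{a3}) with $L=\infty$,
\[
(T-T_\ell^{(q)})f=(1-T_\ell V)W(-B_\ell S)^qv,\qquad v:=\Pi(1-VT_\ell)f.
\]
Let $\rho(x)=e^{-c\sqrt{|x|}}$ with $c$ small. By Step 2, $|v|\lesssim\rho(\cdot-x_0)$. Interpolating between Step 5 and (\ref{vertex}) gives
$\|b_\ell(x,y)\|_{pq}\lesssim\ell^{-1/7}\rho(x-y)$. By H\"older's inequality in probability,
\[
\|((B_\ell S)^qv)(x)\|_p\lesssim\ell^{-q/7}\big((\rho*|S|)^{*q}*\rho\big)(x-x_0).
\]
By (\ref{S}), the kernel $|S|$ belongs to $L^r(\R^d)$ for every $r>1$. So the convolution on the right is in $L^2\cap L^\infty$, by Young's inequality.
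Minkowski's inequality and $\|(1-T_\ell V)W\|\lesssim1$ finish the proof. \qed

\bigskip

{\sc Proof of Theorem \ref{Tcum}}. We put $L=1/\e$, $\ell=L^{1/8}$ and $M=L/\ell$, and work in units of $\ell$.

\medskip

{\bf Step 1}. Reduction to chains. A {\it chain} is a random variable
\begin{equation}\label{chain}
M^{-d}\big(g(\cdot/M),\,A_0SA_1S\cdots SA_jf(\cdot/M)\big),
\end{equation}
where $A_0,\ldots,A_j$ are vertices. For every $s$ there is $q=q(d,s)$ such that each observable satisfies
$\|O_\e-\tilde O\|_p\lesssim L^{-s}$ for all $p<\infty$, where $\tilde O$ is a sum of $q+1$ chains with $j\le q$.
Their vertices depend on $\ell$, but not on $f$, $g$ or $M$.

\medskip

{\bf Step 2}. Reduction to graphs. If $n(q+1)\le\ell$, the joint cumulant of $n$ such chains is a finite sum of terms $M^{nd}I(M)$,
with $I$ as in case (a) of Lemma \ref{L} and $D_0=(2n-1)d$. The maps $l_0,l_e$ come from a finite list determined by $n$ and $q$.
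The $m_e$ are entries of $m$. The function $F$ is a product of Fourier transforms of components of the $2n$ test fields.
The functions $\Phi$ depend neither on $M$ nor on the test fields, and stay in a bounded subset of $C_c^\infty$ as $\ell$ varies.

\medskip

{\bf Step 3}. Conclusion.

\medskip

{\sc Argument for Step 1}. In the original units, we cut $\zeta'f(\e\cdot)$ into pieces supported in unit cubes.
Their $L^2$ norms have deterministic bounds that sum to $\lesssim L^d$. By Theorem \ref{Tpath}, replacing $T$ by $T_\ell^{(q)}$ in (\ref{obs}) costs
$\lesssim L^{d/2}\ell^{-q/7}$. Next, we apply $\Pi$ to $f(\cdot/M)$ and $g(\cdot/M)$. This costs less than any power of $M^{-1}$,
since $f,g$ are Schwartz fields and $T_\ell^{(q)}$ is bounded. Because $S=\Pi S\Pi$, formula (\ref{Tq}) now is a sum of chains, with the vertices
\[
\Pi\zeta^*T_\ell\zeta'\Pi,\qquad\Pi\zeta^*(1-T_\ell V)\Pi,\qquad-B_\ell,\qquad\Pi(1-VT_\ell)\zeta'\Pi.
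\]

\medskip

{\sc Argument for Step 2}. We write each chain as an integral of kernels, in components. By (\ref{S}), (\ref{vertex}) and Young's inequality,
the integrand has a deterministic integrable majorant. We use the formula of Leonov \& Shiryaev \cite{LS} for cumulants of products.
It expresses the cumulant as a sum over those partitions of the set of all vertices that connect the $n$ chains.
In each term, the $\nu$ kernels that form a block are replaced by their joint cumulant
\[
\mathcal{K}(x_1,y_1,\ldots,x_\nu,y_\nu)=\kappa_\nu\big(b^1(x_1,y_1),\ldots,b^\nu(x_\nu,y_\nu)\big).
\]
Let $\Delta$ be the diameter of these $2\nu$ points. Either the $x_i$ have diameter at least $\Delta/2$, or $|x_i-y_i|\ge\Delta/4$ for some $i$.
So (\ref{cum}) and (\ref{vertex}) give
\begin{equation}\label{K}
|\mathcal{K}|\le(C\nu)^{C\nu}\omega\Big(\frac\Delta{4\nu}\Big).
\end{equation}
Shift all $2\nu$ points by $z$. As a function of $z$, $\mathcal{K}$ is $\ell^{-1}\Z^d$-periodic and has frequencies of modulus at most $4\nu<2\pi\ell$.
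Hence it does not depend on $z$. The Fourier transform of $\mathcal{K}$ is therefore a function on the subspace where the $2\nu$ frequencies sum to zero,
times Lebesgue measure on that subspace. This function vanishes unless all frequencies have modulus at most $2$.
By (\ref{K}), each of its derivatives is bounded uniformly in $\ell$.

Consider the connected graph whose nodes are the blocks. Its edges $e\in E$ are the factors $S$ (loops are allowed),
and it has $2n$ legs, one for each test field. Orient edges and legs along their chain.
Let $X_0$ be the space of real flows on edges and legs that are conserved at each node.
Let $l_e$ be the flow through $e$, and let $l_0$ list the flows through the legs. The unit flow along a chain shows that $l_e\neq0$ for each of its edges.
Since the graph is connected, $l_0$ maps onto the $(2n-1)$-dimensional space $Y_0$ on which inflow equals outflow.

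In Fourier variables, and by (\ref{S}), our term thus takes the form (\ref{I}). The prefactor is $M^{-nd}M^{2nd}$,
where the second factor comes from the Fourier transforms of the dilated test fields. Up to powers of $2\pi$, $\dd k$ is Lebesgue measure in the
frequencies of $2n-1$ legs and of the edges outside a spanning tree. To justify the passage to Fourier variables, multiply the kernel of $S$ by $\chi(\cdot/R)$ and
let $R\uparrow\infty$. Dominated convergence applies on both sides, because $l_ek\ne0$ for almost every $k$.

\medskip

{\sc Argument for Step 3}. Let $y(L):=L^{(n-1)d}\kappa_n(O^1_{1/L},\ldots,O^n_{1/L})$, and let $\tilde y$ be the same expression for the $\tilde O^i$.
Differentiation only changes the test fields. Displaying these as arguments, we have
\[
\D O[g,f]=-O[(\tfrac d2+x\cdot\nabla)g,f]-O[g,(\tfrac d2+x\cdot\nabla)f].
\]
The same identity holds for $\tilde O$, provided $\ell$ is held fixed while we differentiate, so that $L\frac{\rm d}{{\rm d}L}=M\frac{\rm d}{{\rm d}M}$.
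Hence $P_N(\D)y$ and $P_N(\D)\tilde y$ are the same linear combination of cumulants of observables and of their approximations.
Only after differentiating do we set $\ell=L^{1/8}$. By Step 1 with $s=N+nd$, the two expressions differ by $\lesssim L^{-N}$.

By Step 2, $\tilde y$ is $\ell^{(n-1)d}$ times a sum of terms $M^{D_0}I(M)$. So (\ref{euler}) gives
\[
|P_N(\D)y(L)|\lesssim\ell^{(n-1)d}M^{-N}+L^{-N}\lesssim L^{-N/2}\qquad\mbox{for }N\ge nd\mbox{ and large }L.
\]
The scale $\ell$ has disappeared from this estimate. For odd $N$, (\ref{ode}) gives (\ref{main}) up to relative order $N/2$.
The coefficients of such an expansion are unique. So they do not depend on $N$, and they are multilinear in the test fields.

For the last statement, fix $N>2(i+jd)$ with $N\ge nd$. Collect the functionals from Lemma \ref{L} for all graphs and components in Step 2.
They define finitely many multilinear forms in the test fields, which depend only on $d,n,N,a_h$.
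Take a finite linear combination of tensor products of test fields on which all these forms vanish.
The corresponding combination of the $\tilde y$ is $O(\ell^{(n-1)d}M^{-N})$. So that of the $y$ is $O(L^{-N/2})$, and its coefficient $c_{ij}$ vanishes.
Hence $c_{ij}$ is a linear combination of these forms. \qed

\bigskip

{\sc Proof of Corollary \ref{C}}. We keep $L,\ell,M$ as above. Fix $N$, and choose $q$ so large that
$\tilde Z:=L^{d/2}(\tilde O-\langle\tilde O\rangle)$ satisfies $\|Z_\e-\tilde Z\|_p\lesssim L^{-2N}$ for all $p$.
Let $\kappa_n$ denote the cumulants of $\theta\cdot\tilde Z$, for a unit vector $\theta$.

\medskip

We first revisit Step 2 of the previous proof, now with constants independent of $n$. There are at most $(Cn)^{Cn}$ choices of chains, components and partitions.
Since $\omega$ is a stretched exponential, the integral of (\ref{K}) over $2\nu-1$ of the points is at most $(C\nu)^{C\nu}$. Hence $|\Phi|\le(Cn)^{Cn}$.
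The edges outside a spanning tree carry frequencies of modulus at most $2$, and the integration over the legs gives at most $C^nM^{-(2n-1)d}$.
Since $M=L^{7/8}$ and $d\ge2$, we obtain
\[
|\kappa_n|\le(Cn)^{Cn}L^{nd/2}M^{-(n-1)d}\le(Cn)^{Cn}L^{-n/6}\qquad\mbox{for }3\le n\le\frac\ell{q+1}.
\]
Let $s=2\lfloor L^c\rfloor$. If $c$ is small and $L$ is large, then $s\le L^{1/12}$ and $|\kappa_n|\le L^{-n/12}$ for $3\le n\le s$.
By Theorem \ref{Tcum}, each moment of $Z_\e$ is bounded, so that $\kappa_2\lesssim1$.

\medskip

The entire function $H(z)=\exp(\sum_{n=2}^s\kappa_nz^n/n!)$ is bounded by $e^{Cs}$ on $|z|=\sqrt s$. So its Taylor coefficients satisfy
$|H_n|\le e^{Cs}s^{-n/2}$. For $n\le s$ they equal $\langle(\theta\cdot\tilde Z)^n\rangle/n!$. Since $s$ is even, Taylor's formula gives, for $0\le t\le s^{1/4}$,
\[
\big|\langle e^{it\theta\cdot\tilde Z}\rangle-H(it)\big|\le2\sum_{n\ge s}|H_n|t^n\le4e^{Cs}s^{-s/4}\lesssim L^{-N}.
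\]
In this range $t\le L^{1/48}$. So the terms with $n>16N$ contribute $O(L^{-N})$ to the exponent of $H(it)$.
In the other terms we may replace $\kappa_n$ by the cumulant of $\theta\cdot Z_\e$, with the same error. With $\xi=t\theta$ and $Q$ the covariance of $Z$, we have shown
\[
\en{e^{i\xi\cdot Z_\e}}=\exp\big(-\tfrac12\xi\cdot Q\xi+E_\e(\xi)\big)+O(\e^N)\qquad\mbox{for }|\xi|\le s^{1/4}.
\]
Here $E_\e$ is a polynomial in $i\xi$ of degree at most $16N$, and $|E_\e(\xi)|\lesssim1$ in this range.
By (\ref{main}), its coefficients are $O(\e)$ and have complete expansions in $\e$, $\e^{d/2}$ and $\e^d\ln\e$.
Expanding the exponential defines the polynomials $R_{ij}$, and yields, for some $N'$,
\[
\Big|\en{e^{i\xi\cdot Z_\e}}-e^{-\frac12\xi\cdot Q\xi}\sum_{i'/2+jd<N}\e^{i'/2}(\e^d\ln\e)^jR_{i'j}(i\xi)\Big|\lesssim\e^{N-\frac14}(1+|\xi|)^{N'}.
\]
For $|\xi|>s^{1/4}$ this holds trivially after enlarging $N'$, since $s$ is a power of $L$. It remains to integrate against the Fourier transform of $\Psi$. \qed

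\bigskip

{\sc Proof of Theorem \ref{Tgreen}}. Write $\mathcal{M}(x)$ for the left-hand side of (\ref{green}), and fix a large odd $N$.

\medskip

{\bf Step 1}. For every large dyadic $L$ there is a smooth function $\mathcal{M}_L$ on the annulus $\frac L4\le|x|\le4L$ such that
\begin{align}
|\mathcal{M}-\mathcal{M}_L|&\lesssim L^{-N-nd}\quad\mbox{at lattice points},\label{g1}\\
|P_N(x\cdot\nabla)(|x|^{nd}\mathcal{M}_L)|&\lesssim L^{-3N/4},\label{g2}\\
|\nabla^r\mathcal{M}_L|&\lesssim L^{-r}\quad\mbox{for every }r\ge0.\label{g3}
\end{align}

\medskip

{\bf Step 2}. Gluing and conclusion.

\medskip

{\sc Argument for Step 1}. Take $\ell=L^{1/8}$ and $q$ large, and replace $T$ by $T_\ell^{(q)}$ by means of Theorem \ref{Tpath}.
The term $(g_x,T_\ell f)$ is smaller than every power of $L^{-1}$, since $T_\ell$ is local. In units of $\ell$, and with $x'=x/\ell$, what is left of $\G_i(x)$ is
\[
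\sum_{j<q}\big(u_i,S(-B_\ell S)^jv_i\big),\qquad u_i:=\Pi(1-T_\ell V)^*g_{i,x},\quad v_i:=\Pi(1-VT_\ell)f_i.
\]
We multiply these $n$ expressions and write them as integrals, in components. We treat $U=\prod_iu_i(y_i)$ and $U'=\prod_iv_i(y_i')$ as two single random variables.
By Step 2 in the proof of Theorem \ref{Tpath}, $U$ is localized at $x'$ and is $\lesssim\prod_ie^{-c\sqrt{|y_i-x'|}}$. The same holds for $U'$ at the origin.
We expand the expectation into cumulants, that is, into a sum over the partitions of the set formed by $U$, $U'$ and the factors $b_\ell$.

Suppose that $U$ and $U'$ are in the same block. We bound its cumulant by the geometric mean of (\ref{cum}) and of the product of the pointwise bounds.
For the other blocks we use the pointwise bounds. The resulting integral is $\lesssim\omega(c|x'|)^{1/2}$, which is negligible.

Let $\mathcal{M}_L$ be the sum of the remaining terms, so that (\ref{g1}) holds. In such a term, by stationarity, the cumulant of the block of $U$ is the translate by $x'$
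of a function that does not depend on $x'$. This function decays rapidly and has bounded frequencies, so its Fourier transform is bounded in $C_c^\infty$, uniformly in $\ell$.
The same holds for the block of $U'$, without translation. The other blocks are as in the proof of Theorem \ref{Tcum}.
As there, the term takes the form
\begin{equation}\label{A}
\mathcal{A}(x')=\int_X\Phi(k)\,e^{ix'\cdot l_0k}\prod_{e\in E}m_e(l_ek)\dd k .
\end{equation}
Now $X_0$ consists of the flows on the edges that are conserved at all nodes except those of $U$ and $U'$, and $l_0$ is the net flow into the node of $U$.
Formula (\ref{A}) defines $\mathcal{M}_L$ also off the lattice.

The unit flow along the $i$-th chain has $l_0=1$ and vanishes on the edges of the other chains. So a representation of $l_0$ as a combination of the $l_e$
must use an edge from each of the $n$ chains. We are thus in case (b) of Lemma \ref{L}, with $M=|x'|$.
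This bounds the left-hand side of (\ref{g2}) by $C\ell^{nd}L^{-7N/8}$, which suffices for large $N$.

For (\ref{g3}), let $\Theta$ be a $d\times d$ matrix close to the identity. In the integral for $\mathcal{A}(\Theta x')$, take $\Theta^*k$ as the new variable,
with $\Theta^*$ acting on the factor $\R^d$ of $X$. Then $\Theta$ appears only in the Jacobian, in $\Phi$, and in the $m_e$.
As the $m_e$ are smooth and homogeneous of degree zero, each derivative of $\mathcal{A}(\Theta x')$ in $\Theta$ is bounded uniformly in $x'$.
The choice $\Theta={\rm id}+z\otimes x'/|x'|^2$ gives $|\nabla^r\mathcal{A}(x')|\lesssim|x'|^{-r}$, which is (\ref{g3}).

\medskip

{\sc Argument for Step 2}. By polynomial interpolation, a smooth function is bounded at any point by a constant times the sum of its
maximum over nearby lattice points and the nearby supremum of its $r$-th derivative. So (\ref{g1}) and (\ref{g3}) imply
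$|\mathcal{M}_{2L}-\mathcal{M}_L|\lesssim L^{-N-nd}$ for all $x$ with $L\le|x|\le3L$. Interpolating with (\ref{g3}), we get there
\begin{equation}\label{g4}
L^r|\nabla^r(\mathcal{M}_{2L}-\mathcal{M}_L)|\lesssim L^{1-N-nd}\qquad\mbox{for every }r.
\end{equation}
Take a smooth dyadic partition of unity $\sum_L\vartheta(x/L)=1$ with $\vartheta$ supported in $\{\frac34\le|x|\le2\}$. For large $|x|$ put
\[
y(x):=|x|^{nd}\sum_L\vartheta(x/L)\mathcal{M}_L(x).
\]
At lattice points, $y=|x|^{nd}\mathcal{M}+O(|x|^{-N})$. By (\ref{g2}) and (\ref{g4}), $P_N(x\cdot\nabla)y=O(|x|^{-3N/4})$.
Interpolating once more with (\ref{g3}) gives $|x|^r|\nabla^rP_N(x\cdot\nabla)y|\lesssim|x|^{-N/2}$ for every $r$.
We apply (\ref{ode}) in the radial variable, with values in $C^r$ of the unit sphere. This gives (\ref{green}) up to relative order $N/2$, with smooth coefficients.
These are determined by $\mathcal{M}$ on rational directions, hence everywhere, and so they do not depend on $N$. \qed

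\bigskip

{\sc Proof of Lemma \ref{L}}. Put $N_0=N+D_0$, and write $I_\Phi$ for (\ref{I}). Let $D$ be the codimension in $X$ of the common kernel of $l_0$ and the $l_e$.
It is a multiple of $d$. Define
\[
Q_D(z):=\prod_{\substack{D_0\le D'\le D\\ D'\in d\Z}}\ \prod_{s=D'}^{N_0}(z+s),
\]
where empty products equal $1$. We prove by induction on $D$ that
\begin{equation}\label{l1}
|Q_D(\D)I_\Phi(M)|\lesssim M^{-N_0}\qquad\mbox{for all }M>0,
\end{equation}
uniformly for $\Phi$ in bounded sets. The assumptions of the lemma are inherited by subsets of $E$, so the induction may pass to such subsets.

Integrating $\Phi$ over the common kernel, we may assume $\dim X=D$. The substitution $k\mapsto k/M$ leaves the $m_e$ unchanged, and shows that
\begin{equation}\label{l2}
\D I_\Phi=-I_{(D+k\cdot\nabla)\Phi}.
\end{equation}
This has two immediate consequences. First, (\ref{l1}) is trivial for $M\le1$. Second, (\ref{l1}) remains true if $Q_D$ is replaced by a polynomial multiple.
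Since $P_N(z+D_0)$ is such a multiple, (\ref{l1}) implies (\ref{euler}).

\medskip

In case (b), suppose that $l_0$ is not in the span of the $l_e$, which is automatic if $D<D_0$. Then there is $v\in X_0$ with $l_0v=1$ and $l_ev=0$ for all $e$.
Repeated integration by parts in the direction $v\otimes\theta$ gives $|I_\Phi|\lesssim M^{-N_0}$. In both cases we may therefore assume $D\ge D_0$.

\medskip

We first treat functions $\Phi$ supported in $\{\frac12\le|k|\le2\}$, and claim that for them
\begin{equation}\label{l3}
|Q_{D-d}(\D)I_\Phi(M)|\lesssim M^{-N_0}.
\end{equation}
By a fixed partition of unity, we may assume that $\Phi$ is supported in a closed ball around a point $k_*\neq0$,
so small that those of the maps $l_0,l_e$ that do not vanish at $k_*$ have no zero in it.
We absorb the corresponding smooth factors $m_e(l_ek)$ into $\Phi$. The remaining edges are $E_*=\{e:l_ek_*=0\}$.
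Suppose that $l_0k_*\ne0$. In case (a), $|I_\Phi|\lesssim M^{-N_0}$ by the decay of $F$. In case (b), the same holds because $l_0$ is not in the span of $(l_e)_{e\in E_*}$.
Suppose instead that $l_0k_*=0$. Then $k_*$ lies in the common kernel for $E_*$, whose codimension is thus at most $D-d$, and the induction hypothesis applies.
(In case (a) with $D=D_0$ this alternative cannot occur, which starts the induction.) This proves (\ref{l3}).

\medskip

For general $\Phi$, let $r=\max\{N_0-D+1,0\}$. By (\ref{l2}),
\[
\prod_{s=D}^{N_0}(\D+s)\,I_\Phi=I_{\Phi'},\qquad\Phi':=\prod_{i=0}^{r-1}(i-k\cdot\nabla)\Phi.
\]
The Taylor coefficients of $\Phi'$ at the origin vanish below degree $r$. A dyadic partition of unity therefore gives
$\Phi'=\sum_{j\ge j_0}2^{-jr}\Phi_j(2^j\cdot)$, where the $\Phi_j$ are supported in $\{\frac12\le|k|\le2\}$ and form a bounded set. By homogeneity,
\begin{equation}\label{l4}
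I_{\Phi'}(M)=\sum_{j\ge j_0}2^{-j(r+D)}I_{\Phi_j}(2^{-j}M).
\end{equation}
We apply $Q_{D-d}(\D)$ term by term and use (\ref{l3}). The result is $\lesssim M^{-N_0}\sum_j2^{-j(r+D-N_0)}$,
and the series converges because $r+D>N_0$. This is (\ref{l1}).

\medskip

The second statement of the lemma follows by the same induction, now for the claim that $|I_\Phi|\lesssim M^{-N_0}$ for all $\Phi$
once $F$ satisfies finitely many linear conditions. For $\Phi$ supported in the annulus, the argument for (\ref{l3}) gives this from the induction hypothesis.
By (\ref{l4}), it then holds for every $\Phi$ whose Taylor coefficients vanish below degree $r$.
A general $\Phi$ differs from such a function by a bounded linear combination of finitely many fixed functions, namely monomials times a cut-off.
For each of these, (\ref{euler}) with $N+1$ in place of $N$ and (\ref{ode}) expand $M^{D_0}I$ up to $O(M^{-N-1/2})$.
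The finitely many coefficients are linear in $F$, and we add their vanishing to the list of conditions. \qed

\end{document}
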